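# The Schmid–Bulgadaev transition for a particle interacting with a quantized radiation field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a quantum particle in a cosine potential, minimally coupled to a radiation field that propagates in one dimension. This is the Ohmic Caldeira–Leggett model, which also describes a resistively shunted Josephson junction. Schmid and Bulgadaev predicted that the particle localizes exactly when the dimensionless friction constant $\alpha$ exceeds $1$, whatever its mass and the depth of the potential. We prove this prediction. The low-frequency mobility tends to $0$ for $\alpha>1$, tends to its free value for $\alpha<1$, and stays strictly in between for $\alpha=1$. Both phases are obtained from one theorem on screening in one-dimensional log-gases. As a byproduct we locate the roughening transition of the discrete Gaussian chain with inverse square interaction.

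## 1 Introduction

A Feynman–Kac formula turns the semi-group of a particle interacting with a quantized radiation field into an integral over paths. Güneysu, Matte and Møller [GMM] established such formulas for a large class of models, with applications to spectral theory in view. Since the formulas hold at every coupling strength, they can reach effects that perturbation theory misses. One such effect is that the field may prevent the particle from spreading. The basic example arises when the radiation propagates in one dimension, as in a transmission line. The coupling is then singular in the infra-red, and the field exerts Ohmic friction [CL].

Schmid [Sc] and Bulgadaev [Bu] predicted that a particle in a periodic potential, subject to such friction, undergoes a zero-temperature phase transition at a universal value of the friction constant. Their argument rests on expansions for very shallow and very deep potentials. The region in between is out of reach of these expansions, and the prediction has been disputed in recent years. The present article proves it for all depths.

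### 1.1 The model and main results

The Hamiltonian is formally
$$H=\frac1{2m}(p-A)^2-z\cos\varphi+H_{\rm f},\qquad m,z>0. \tag{1.1}$$
Here $\varphi\in\mathbb R$ is the position of the particle, $H_{\rm f}$ is the field energy, and $A$ is the vector potential in the dipole approximation. The squared coupling function behaves like $\eta/\pi\omega$ at small photon frequencies $\omega$. It is not integrable, so the model lies beyond the hypotheses of [GMM] and has to be defined as a limit.

Integrating out the field at inverse temperature $\beta$ gives a probability measure on $\beta$-periodic paths, with formal density
$$\exp\Big(-\frac1{2\beta}\sum_{k}K(k)|\hat\varphi(k)|^2+z\int_0^\beta\cos\varphi_t\,dt\Big). \tag{1.2}$$
The sum runs over the non-zero Matsubara frequencies $k_j=2\pi j/\beta$. The standard choice is $K(k)=mk^2+\eta|k|$, and Hyp. 2.1 below also allows the usual ultra-violet cut-offs. We set
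$$\alpha:=2\pi\eta .$$
For a Josephson junction shunted by a resistance $R$, the variable $\varphi$ is the phase, $z$ is the Josephson energy, and $\alpha=R_Q/R$, where $R_Q$ is the resistance quantum.

Let $\langle\cdot\rangle$ denote the expectation in (1.2). The *mobility* and the *mean square displacement* are
$$\mu_\beta(k):=\frac{K(k)}\beta\langle|\hat\varphi(k)|^2\rangle,\qquad M_\beta(t):=\langle(\varphi_t-\varphi_0)^2\rangle=\frac2\beta\sum_k(1-\cos kt)\frac{\mu_\beta(k)}{K(k)}. \tag{1.3}$$
For $z=0$ one has $\mu_\beta=1$ and $M_\beta(t)=\frac4\alpha\log(1+|t|)+O(1)$, for $|t|\le\beta/2$. In general, $0\le\mu_\beta\le1$.

**Theorem 1.1.** *Assume Hyp. 2.1 and let $z>0$. There are constants $c,C,\delta>0$, depending only on $K$ and $z$, such that the following holds for all $\beta\ge6$, all Matsubara frequencies $0<k\le1$, and all $|t|\le\beta/2$.*

1. *If $\alpha>1$, then $\mu_\beta(k)\le Ck^\delta$ and $M_\beta(t)\le C$.*
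2. *If $\alpha<1$, then $1-\mu_\beta(k)\le Ck^\delta$ and $|M_\beta(t)-\frac4\alpha\log(1+|t|)|\le C$.*
3. *If $\alpha=1$ and $k\le c$, then $c\le\mu_\beta(k)\le1-c$.*

The bounds are uniform in $\beta$, so they hold in the zero-temperature limit along any sequence. In the language of circuits, the junction is superconducting for $R<R_Q$ and insulating for $R>R_Q$, for every ratio of Josephson energy to charging energy.

The proof has four steps.

*Step 1.* Given any weights on a finite subset of the unit circle, consider the log-gas with pair factor $|x-x'|^2$. The variance $T_a\le 1$ of the linear statistic of the Blaschke factor with zero at $a$ measures screening at the scale $1-|a|$. In Sect. 3 we show that $1/T_a$ is subharmonic, with an explicit lower bound on its Laplacian.

*Step 2.* A log-gas with pair factor $|x-x'|^{2\kappa}$, $\kappa<1$, is a mixture of the gases of Step 1, with weights multiplied by the exponential of a logarithmically correlated Gaussian field. This field supplies noise at every scale. In Sect. 4 we show that the noise forces $T_a$ towards $1$ at a polynomial rate.

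*Step 3.* In Sect. 5 we find two log-gases inside (1.2), by conditioning. One consists of the charges produced by expanding the cosine and has $\kappa=1/\alpha$. The other consists of $2\pi$-kinks of the path and has $\kappa=\alpha$.

*Step 4.* Perfect screening by charges means vanishing mobility, and perfect screening by kinks means free mobility. This is carried out in Sect. 6.

The same argument applies to integer-valued heights.

**Theorem 1.2.** *Let $K$ be even and $2\pi$-periodic, with $c|k|\le K(k)\le C|k|$ on $[-\pi,\pi]$ and $K(k)=\eta|k|+O(k^2)$. For integers $\beta\ge6$, give the functions $\varphi:\mathbb Z/\beta\mathbb Z\to2\pi\mathbb Z$, modulo constants, the weight (1.2) with $z=0$ and $k\in(-\pi,\pi]$. Then, uniformly in $\beta$ and in the integers $|t|\le\beta/2$, $M_\beta(t)$ is bounded if $\alpha>1$, and equals $\frac4\alpha\log(1+|t|)+O(1)$ if $\alpha<1$.*

For the periodized energy $J\sum_{i<j}(n_i-n_j)^2/(i-j)^2$, with $n=\varphi/2\pi$, one has $\alpha=J$. Its roughening transition is therefore at $J=1$.

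### 1.2 Relation to earlier work

**Remark 1.3.** (1) The phase diagram of Thm. 1.1 was obtained by perturbative renormalization and duality in [Sc, Bu, GHM, FZw, KF]. A Bethe ansatz solution of the scaling limit is given in [FLS]. These arguments are not rigorous.

(2) Murani et al. [Mu] denied the existence of the insulating phase. Masuki et al. [MSOA] found numerically a phase boundary that depends on $z$; see the objections in [SFS] and the experiment [Ku]. Thm. 1.1 decides the question for the model (1.2). It does not address whether (1.2) describes a particular circuit.

(3) The closest rigorous results I know concern the chain of Thm. 1.2. Kjaer and Hilhorst [KH] found its duality and a self-dual example with logarithmic fluctuations. Fröhlich and Zegarlinski [FZe] proved localization at sufficiently low temperature. Garban [Ga] proved that the integer constraint is invisible at large scales at sufficiently high temperature. For the two-level analogue of (1.1), see [SD]. To my knowledge, the critical value had not been established for either model considered here.

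(4) Several ingredients are known. The determinantal structure of lattice Coulomb gases at one special temperature goes back to Gaudin [Gau]. Lem. 3.1 states the equations of the Toeplitz lattice [AvM], and the bounds in Lem. 2.5 are of the type found in [FP]. The use of subharmonicity is inspired by Kotani theory [Ko]. Our differential inequality can be read as a non-perturbative substitute for the flow equation of Matveev, Yue and Glazman [MYG]. The view of Sect. 5 as a reconstruction problem is related to [GS].

(5) The exponent $\delta$ is not optimal, and we do not compute the mobility at $\alpha=1$.

## 2 Definitions, assumptions, and examples

We write $\mathbb T:=\mathbb R/\beta\mathbb Z$, $x(t):=e^{2\pi it/\beta}$ and $\hat f(k):=\int_{\mathbb T}f(t)e^{-ikt}dt$. For $t\in\mathbb T$, $|t|$ is the distance to $0$. For a measure $q$ we write $q(f):=\int f\,dq$, and a finite set is identified with its counting measure. Throughout, $\beta\ge6$. The constants $c,C>0$ may change from line to line and never depend on $\beta$. We abbreviate $\mu:=\mu_\beta$.

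### 2.1 The path measure

**Hypothesis 2.1.** There are $m,\eta>0$ and a measure $\varsigma\ge0$ on $(0,\infty)$, with $\int(1+\omega^2)^{-1}d\varsigma<\infty$, such that
$$K(k)=mk^2+\int\frac{k^2}{k^2+\omega^2}\,\varsigma(d\omega),\qquad K(k)=\eta|k|+O(k^2)\quad(k\to0).$$

In particular, $K(k)$ is comparable to $|k|(1+|k|)$.

**Example 2.2.** The measure $\varsigma=\frac{2\eta}\pi d\omega$ gives $K(k)=mk^2+\eta|k|$. It may be multiplied by a sharp, exponential or Drude cut-off.

Let $\mathbb P_0$ be the law of the sum of a uniform constant in $\mathbb R/2\pi\mathbb Z$ and an independent centered Gaussian process with covariance $\beta^{-1}\sum_ke^{ik(t-t')}/K(k)$. By (1.2) we mean the probability measure proportional to $\exp(z\int\cos\varphi)\,\mathbb P_0$.

To relate it to (1.1), take a finite sum $\varsigma=\sum_lm_l\omega_l^2\delta_{\omega_l}$ and $\varepsilon>0$, and consider
$$\frac{p^2}{2m}+\frac\varepsilon2\varphi^2-z\cos\varphi+\sum_l\Big(\frac{P_l^2}{2m_l}+\frac{m_l\omega_l^2}2(Q_l-\varphi)^2\Big). \tag{2.1}$$
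Passing to the variables $Q_l-\varphi$ gives (1.1) with $A=\sum_lP_l$, plus the confining term. By the Feynman–Kac formula and a Gaussian integration, the thermal correlation functions of $\varphi$ are given by (1.2) with $K+\varepsilon$ in place of $K$, the mode $k=0$ included.

Now approximate a given $\varsigma$ by finite sums such that $K$ converges pointwise, and let $\varepsilon\downarrow0$. The zero mode becomes uniform modulo $2\pi$. Since $K\ge mk^2$, the rest of the Gaussian process converges in $L^2$ when the Fourier modes are coupled in the obvious way. The density $\exp(z\int\cos\varphi)$ is bounded. Hence the two-point functions of $\sin\varphi$, and of $\hat\varphi(k)$ for $k\neq0$, converge to those of (1.2).

### 2.2 Logarithmic kernels

**Definition 2.3.** A *kernel of strength* $\kappa\ge0$ is a function $v(t)=\beta^{-1}\sum_k\hat v(k)e^{ikt}$ with an even symbol $\hat v\ge0$ satisfying
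$$\big|\hat v(k)-2\pi\kappa/|k|\big|\le C\quad(|k|\le1),\qquad \hat v(k)\le C/k^2\quad(|k|\ge1).$$
We write $v(q,q'):=\iint v(t-t')\,q(dt)\,q'(dt')$.

**Lemma 2.4.** *Let $v$ be such a kernel. Then $0\le v(0)-v(t)\le C\log(1+|t|)$. Let $U$ be a continuous process on $\mathbb T$, or a process on a finite subset of $\mathbb T$, with*
$$\mathbb E\,e^{\lambda(U(t)-U(t'))}\le e^{\lambda^2(v(0)-v(t-t'))},\qquad\lambda\in\mathbb R. \tag{2.2}$$
*Then $\mathbb E\exp(2\operatorname{osc}_JU)\le C(2+|J|)^C$, for every arc $J$.*

*Proof.* The first claim follows from $\hat v(k)\le C/(|k|(1+|k|))$ by comparing the sum with an integral. On an arc of length at most one, the increments of $U$ are therefore sub-Gaussian with variance $C|t-t'|$. Dyadic chaining shows that the oscillation on such an arc has Gaussian tails. Cover $J$ by at most $|J|+1$ such arcs, bound the exponential of the maximum by a sum, and use the Cauchy–Schwarz inequality and (2.2) for the increments between the arcs. ∎

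### 2.3 The gas of charges

Let $v_{\rm c}$ be the kernel with symbol $1/K$. It has strength $1/\alpha$. Let $q$ be the signed configuration of two independent Poisson processes of intensity $z/2$, carrying the charges $+1$ and $-1$, reweighted by
$$e^{-v_{\rm c}(q,q)/2}\,1_{\{q(\mathbb T)=0\}}. \tag{2.3}$$
We write $\langle f,Kf'\rangle$ for the Cameron–Martin product of $\mathbb P_0$, and $\langle\varphi,Kf\rangle$ for the associated linear functional. Both ignore constants.

**Lemma 2.5.** *Let $d$ be a finite real measure of total mass zero, and let $f$ be a real Cameron–Martin function. Let $N_I$ be the number of charges in a Borel set $I$, and let $u\ge0$. Then*
$$\mathbb E\,e^{v_{\rm c}(q,d)}\le e^{v_{\rm c}(d,d)/2},\qquad\langle e^{\langle\varphi,Kf\rangle}\rangle\le e^{\langle f,Kf\rangle/2},\qquad\mathbb E(1+u)^{N_I}\le e^{uz|I|}. \tag{2.4}$$
*Moreover, let $G(k):=\int_{\mathbb T}e^{ikt}\langle\sin\varphi_t\sin\varphi_0\rangle dt$. Then, for $k\ne0$,*
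$$\beta^{-1}\mathbb E|\hat q(k)|^2=K(k)(1-\mu(k))=z^2(G(0)-G(k)). \tag{2.5}$$
*In particular, $0\le\mu\le1$.*

*Proof.* Expand $\exp(z\int\cos\varphi)$ in powers of $z$. The Gaussian integral gives the first factor in (2.3), and the uniform constant gives the second. In this way we obtain
$$\Big\langle e^{i\int\varphi\,\mathrm dd}\Big\rangle=e^{-v_{\rm c}(d,d)/2}\,\mathbb E\,e^{-v_{\rm c}(q,d)},\qquad \mathbb E(1+u)^{N_I}=\big\langle e^{uz\int_I\cos\varphi}\big\rangle,$$
$$\mathbb E\,e^{iq(f)}=\big\langle e^{z\int(\cos(\varphi+f)-\cos\varphi)}\big\rangle=e^{-\langle f,Kf\rangle/2}\langle e^{\langle\varphi,Kf\rangle}\rangle .$$
The last equality is the Cameron–Martin formula. These identities imply (2.4).

Now expand the last line to second order in $f$. This gives the first equality in (2.5), together with $\beta^{-1}\mathbb E|\hat q(k)|^2=z\langle\cos\varphi_0\rangle-z^2G(k)$. The latter holds for $k=0$ as well, where its left hand side vanishes. ∎

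**Lemma 2.6.** *Let $\nu$ be $\mu$ or $1-\mu$. For positive Matsubara frequencies $k\le2$ and $k'$,*
$$\nu(k')\le C\,\frac k{k'}\Big(1+\frac{k'}k\Big)^3\nu(k).$$

*Proof.* For the operator (2.1), the eigenfunction expansion writes the Fourier transform of a thermal autocorrelation function as $\int\omega^2(k^2+\omega^2)^{-1}\varrho(d\omega)$, for $k\neq0$. Here $\varrho\ge0$, and its total mass is the value at $k=0$. Hence both
$$f(k)=k^2\beta^{-1}\langle|\hat\varphi(k)|^2\rangle\qquad\text{and}\qquad f(k)=G(0)-G(k)$$
are positive superpositions of the functions $k^2/(k^2+\omega^2)$. They satisfy $f(k')\le\max\{1,k'^2/k^2\}f(k)$, and this inequality survives the limit of Subsect. 2.1. The two functions equal $k^2\mu/K$ and $z^{-2}K(1-\mu)$, respectively. It remains to use that $K(k)$ is comparable to $k(1+k)$. ∎

## 3 The determinantal gas

Let $\Sigma$ be a finite subset of the unit circle, with weights $w:\Sigma\to(0,\infty)$. For $0\le n\le|\Sigma|$, give each subset $X\subset\Sigma$ with $n$ elements the probability
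$$Z_n^{-1}\prod_{\{x,x'\}\subset X}|x-x'|^2\prod_{x\in X}w(x). \tag{3.1}$$
Let $y_n$ be the expectation of $\prod_{x\in X}x$. We put $Z_{-1}=Z_{|\Sigma|+1}=y_{|\Sigma|+1}=0$. For complex random variables, $\operatorname{Var}u:=\mathbb E|u-\mathbb Eu|^2$.

In the next lemma, $\partial$ and $\bar\partial$ are the Wirtinger derivatives in $s\in\mathbb C$ when $w(x)$ is replaced by $w(x)e^{sx+\bar s\bar x}$.

**Lemma 3.1.** *We have*
$$1-|y_n|^2=\frac{Z_{n+1}Z_{n-1}}{Z_n^2}=\operatorname{Var}\sum_{x\in X}x, \tag{3.2}$$
*and, for $n\ge1$,*
$$\bar\partial y_n=(1-|y_n|^2)\,y_{n-1},\qquad\partial y_n=-(1-|y_n|^2)\,y_{n+1}. \tag{3.3}$$

*Proof.* The case $n=0$ is trivial. Put $c_j:=\sum_xw(x)x^j$. By the Cauchy–Binet formula, $Z_n=\det(c_{i-j})$ and $Z_ny_n=\det(c_{i-j+1})$, with $0\le i,j<n$.

We have $\partial c_j=c_{j+1}$ and $\bar\partial c_j=c_{j-1}$. On these determinants, $\partial$ therefore acts by raising the last row index, or equivalently by lowering the first column index. Likewise, $\bar\partial$ raises the last column index.

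Jacobi's identity states that
$$|D|\,|D^{i,i'}_{j,j'}|=|D^i_j|\,|D^{i'}_{j'}|-|D^i_{j'}|\,|D^{i'}_j|,\qquad i<i',\ j<j',$$
where $|\cdot|$ is the determinant and the indices denote deleted rows and columns. Apply it to $D=(c_{i-j})_{0\le i,j\le n}$.

- Rows $0,n$ and columns $0,n$ give $Z_{n+1}Z_{n-1}=Z_n^2(1-|y_n|^2)$.
- Rows $n-1,n$ and columns $n-1,n$ give $Z_{n+1}Z_{n-1}=Z_n^2\,\partial\bar\partial\log Z_n$, and $\partial\bar\partial\log Z_n$ is the variance in (3.2).
- Rows $0,n$ and columns $n-1,n$ give $Z_{n+1}Z_{n-1}y_{n-1}=Z_n^2\,\bar\partial y_n$.

Finally, for $D=(c_{i-j+1})_{0\le i,j\le n}$, rows $0,n$ and columns $0,1$ give $Z_{n+1}y_{n+1}Z_{n-1}=-Z_n^2\,\partial y_n$. ∎

From now on, fix $n$ with $1\le n\le|\Sigma|-1$. For $|a|<1$, let
$$b_a(x):=\frac{x-a}{1-\bar ax},\qquad P_a(x):=\frac{1-|a|^2}{|x-a|^2},\qquad T_a:=\operatorname{Var}X(b_a).$$
On the unit circle,
$$|b_a(x)-b_a(x')|^2=|x-x'|^2P_a(x)P_a(x'). \tag{3.4}$$
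Hence $b_a(X)$ is again a gas of the form (3.1), with the weights $wP_a^{1-n}$. We denote the quantities $y_l$ for these weights by $y_l^a$, and we set
$$A_a:=|y_{n+1}^a|^2+|y_{n-1}^a|^2 .$$
By (3.2), $T_a=1-|y^a_n|^2\in(0,1]$.

**Lemma 3.2.** *We have $(1-|a|^2)^2\,\partial_a\partial_{\bar a}T_a^{-1}\ge A_a/T_a$.*

*Proof.* Write $Z_l[f]$ for the partition function with the weights $wf$. By (3.4), the $l$-particle partition function for the transported weights is $Z_l[P_a^{l-n}]$. So (3.2) gives
$$T_a=(1-|a|^2)^2\,Z_n^{-2}\,Z_{n+1}\big[|x-a|^{-2}\big]\,Z_{n-1}\big[|x-a|^2\big]. \tag{3.5}$$
The function $\log|x-a|^2=-a\bar x-\bar ax+O(|a|^2)$ is harmonic in $a$. At $a=0$, the operator $\partial_a\partial_{\bar a}$ applied to the logarithm of each of the last two factors therefore gives the variance in (3.2). Thus
$$\partial_a\partial_{\bar a}\log T_a\big|_{a=0}=-2+(1-|y_{n+1}|^2)+(1-|y_{n-1}|^2)=-A_0 .$$
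Moreover, $b_{b_a(a')}\circ b_a$ equals $b_{a'}$ up to a phase. Applying the last identity to the transported gas yields $(1-|a|^2)^2\partial_a\partial_{\bar a}(-\log T_a)=A_a$ for every $a$. The claim follows, since $\partial\bar\partial e^f\ge e^f\partial\bar\partial f$ for real $f$. ∎

The next lemma says that noise in a single mode keeps $A_a$ from being small, unless $T_a$ is close to $1$.

**Lemma 3.3.** *Replace $w$ by $w\exp(sb_a+\bar s\bar b_a)$, where $s$ is a circular complex Gaussian variable with arbitrary mean and variance $\sigma^2$. Then*
$$\mathbb E_s\big[T_a^{-1}-1\big]\le\big(4\sigma^2+(2+\sigma^{-1})^2\big)\,\mathbb E_s\big[A_a/T_a\big].$$

*Proof.* By transport we may take $a=0$. Write $T=T_0$, $y=y_n$, $y_\pm=y_{n\pm1}$ and $B=A_0/T$. By (3.3),
$$\partial\log T=\bar y\,y_+-y\,\bar y_-,\qquad|\partial\log T|\le|y_+|+|y_-|\le2 .$$
In particular, $1/T$ grows at most exponentially in $s$.

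Put $u:=T^{-1/2}y$ and $u_+:=T^{-1/2}y_+$. Then $|u|^2=T^{-1}-1$ and $|u_+|^2\le B$. Using (3.3) again, we find
$$|\partial u|^2+|\bar\partial u|^2\le4B,\qquad|\bar\partial u_+-u|\le2\sqrt B .$$
The first bound and the Gaussian Poincaré inequality give $\operatorname{Var}u\le4\sigma^2\mathbb E_sB$. Integration by parts gives
$$|\mathbb E_s\bar\partial u_+|=\sigma^{-2}\big|\mathbb E_s[(s-\mathbb E_ss)u_+]\big|\le\sigma^{-1}(\mathbb E_sB)^{1/2}.$$
With the second bound, this yields $|\mathbb E_su|\le(2+\sigma^{-1})(\mathbb E_sB)^{1/2}$. Now use $\mathbb E_s|u|^2=\operatorname{Var}u+|\mathbb E_su|^2$. ∎

## 4 Screening in logarithmic gases

We identify $\mathbb T$ with the unit circle through $x(t)$, and we set
$$h:=\beta(1-|a|^2).$$
Then $b_a=-a+\sum_{j\ge1}b_jx^j$ with $b_j=(1-|a|^2)\bar a^{j-1}$. The numbers $p_j:=j|b_j|^2$ satisfy
$$\sum_jp_j=1,\qquad\sum_jp_jk_j\le\frac{4\pi}h,\qquad\sum_jp_jk_j^r\le C_rh^{-r}\quad(r\ge-1). \tag{4.1}$$

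**Hypothesis 4.1.** The kernel $v$ has strength $\kappa\in(0,1]$. We are given a $\sigma$-algebra $\mathcal Y$, a $\mathcal Y$-measurable finite set $\Sigma\subset\mathbb T$ whose points have mutual distances at least $1$, and a random subset $X\subset\Sigma$. The cardinality $n$ of $X$ is $\mathcal Y$-measurable, and the following holds.

(a) The conditional law $\pi_{\mathcal Y}$ of $X$ given $\mathcal Y$ is proportional to $e^{-v(X,X)/2}\prod_{t\in X}w(t)$ on the subsets with $n$ elements. The weights $w>0$ are $\mathcal Y$-measurable.

(b) Every arc $J$, including $\mathbb T$ itself, meets both $X$ and $\Sigma\setminus X$ with probability at least $1-Ce^{-c|J|}$.

(c) Let $\Lambda_J$ be the maximum of $\pi_{\mathcal Y}(X)/\pi_{\mathcal Y}(X-\delta_t+\delta_{t'})$ over $t\in X\cap J$ and $t'\in(\Sigma\setminus X)\cap J$, or zero if there is no such pair. Then $\mathbb E\Lambda_J^2\le C(2+|J|)^C$.

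**Theorem 4.2.** *Assume Hyp. 4.1 and put $V(a):=\mathbb E\operatorname{Var}(X(b_a)\,|\,\mathcal Y)$. If $\kappa<1$, there are $C>0$ and $\delta\in(0,1)$ such that*
$$\kappa V(a)\ge1-Ch^{-\delta}\qquad\text{whenever }h\ge1 .$$
*If $\kappa=1$, then $V(a)\ge c$ whenever $h\ge1$ and $\beta\ge C$. The constants depend only on $\kappa$ and on those in Def. 2.3 and Hyp. 4.1.*

*Proof. Step 1: an auxiliary field.* The function $\ell(t):=-2\log|1-x(t)|$ has the symbol $2\pi/|k|$. Consider the two functions
$$\ell_0(t):=2\log_+(1/|t|),\qquad\tau(t):=(1-|t|)_+^2 .$$
Both are supported in $[-1,1]$. Their Fourier transforms are $\hat\ell_0(k)=4\operatorname{Si}(k)/k$ and $\hat\tau(k)=4(k-\sin k)/k^3$. Thus $\hat\ell_0$ is bounded, $\hat\ell_0(k)=2\pi/|k|+O(k^{-2})$ for large $|k|$, and $\hat\tau$ is comparable to $(1+k^2)^{-1}$.

For a sufficiently large constant $C_1$, the symbol
$$\hat g:=\frac{2\pi}{|k|}-\hat\ell_0-\hat v+C_1\hat\tau$$
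therefore defines a kernel $g$ of strength $1-\kappa$, whose coefficients $g_j:=\hat g(k_j)/\beta$ satisfy
$$\frac{1-\kappa}{j(1+k_j)}\le g_j\le\frac Cj,\qquad j\ge1. \tag{4.2}$$
For $|t|\ge1$, the function $v+g$ equals $\ell$ up to a constant.

Let $\xi^0$ be a continuous centered Gaussian process with covariance $g$, independent of everything else, and put
$$\xi:=\xi^0+g*X,\qquad\mathcal G:=\sigma(\mathcal Y,\xi).$$
Given $\mathcal Y$ and $X$, the law of $\xi$ has the density $\exp(X(\xi)-g(X,X)/2)$ with respect to the law of $\xi^0$. By Bayes' formula and (a), the conditional law $\pi$ of $X$ given $\mathcal G$ is the gas (3.1) with the weights $we^\xi$.

We define $T_a$ and $A_a$ for this gas on the event $\mathcal N:=\{1\le n\le|\Sigma|-1\}$, and we put $T_a:=0$ off $\mathcal N$. The event $\mathcal N$ belongs to $\mathcal Y$, and $\mathbb P(\mathcal N)\ge1-Ce^{-c\beta}$ by (b). Set
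$$F(a):=\mathbb E\big[1_{\mathcal N}(T_a^{-1}-1)\big].$$

*Step 2: $F(a)\le C_0$ when $h=1$.* Define $\Lambda'_J$ like $\Lambda_J$, with $\pi$ in place of $\pi_{\mathcal Y}$. For $d=\delta_{t'}-\delta_t$, the density above multiplies the ratio in (c) by $\exp(\xi^0(t)-\xi^0(t')+g(d,d)/2)$. By independence and Lem. 2.4,
$$\mathbb E(\Lambda_J')^2\le C(2+|J|)^C. \tag{4.3}$$

Let $J_r\subset\mathbb T$ consist of the points within distance $r$ of the point with $x(t)=a/|a|$. On $\mathcal N$, let $r(X)$ be the least positive integer such that $J_r$ meets both $X$ and $\Sigma\setminus X$. Choose $t\in X$ and $t'\in\Sigma\setminus X$ in this arc, and put $X':=X-\delta_t+\delta_{t'}$.

Since $1-|a|^2=1/\beta$, we have $P_a\ge c\beta r^{-2}$ on $J_r$. Also $|x(t)-x(t')|\ge4/\beta$. So (3.4) gives
$$|X(b_a)-X'(b_a)|^2\ge cr^{-4},\qquad r=r(X).$$
Let $u$ be $X(b_a)$ minus its $\pi$-mean, as a function of the configuration. Then
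$$cr^{-4}\min\{\pi(X),\pi(X')\}\le2\pi(X)|u(X)|^2+2\pi(X')|u(X')|^2 .$$
For fixed $r$, each $X'$ arises from at most $(2r+1)^2$ configurations $X$. Summing over all $X$ with $r(X)=r$ therefore bounds the right hand side by $Cr^2T_a$. We multiply by $r^{-4}$ and sum over $r$. On $\mathcal N$ this gives
$$T_a\ge c\,\mathbb E\big[r(X)^{-8}(1+\Lambda'_{J_{r(X)}})^{-1}\,\big|\,\mathcal G\big].$$
The inequalities of Jensen and Cauchy–Schwarz, together with (b) and (4.3), now yield
$$\mathbb E[1_{\mathcal N}/T_a]\le C\sum_rr^8\,\mathbb P\big(\mathcal N,\,r(X)=r\big)^{1/2}\,r^{C}\le C\sum_rr^Ce^{-cr}=:C_0 .$$

*Step 3: decay of $F$.* By (3.5) and $|\Sigma|\le\beta$, the derivatives of $\log T_a$ obey deterministic bounds, for fixed $\beta$ and locally uniformly in $a$. So $F$ is finite and smooth, and we may differentiate under the expectation. Lem. 3.2 gives
$$(1-|a|^2)^2\,\partial_a\partial_{\bar a}F\ge\mathbb E[1_{\mathcal N}A_a/T_a]. \tag{4.4}$$

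If $\kappa=1$, the maximum principle gives $F\le C_0$ for $h\ge1$. Conditioning further can only lower the mean variance, so
$$V(a)\ge\mathbb ET_a\ge\frac{\mathbb P(\mathcal N)^2}{1+C_0}.$$
This proves the second assertion.

Now let $\kappa<1$ and fix $a$ with $h\ge1$. Write $\xi=\sum_{j\ne0}\xi_jx^j$. Given $\mathcal Y$ and $X$, the $\xi_j$ with $j\ge1$ are independent complex Gaussian variables, with variance $g_j$ and mean $g_j\overline{X(x^j)}$. Put
$$\zeta:=\sum_{j\ge1}\frac{b_j\bar\xi_j}{g_j},\qquad N_a:=\sum_{j\ge1}\frac{|b_j|^2}{g_j}.$$
Then
$$\zeta=X(b_a)+na+\zeta^0, \tag{4.5}$$
where $\zeta^0$ is a centered Gaussian variable of variance $N_a$, independent of $\mathcal Y$ and $X$. By (4.1) and (4.2),
$$c\le N_a\le\frac{1+4\pi/h}{1-\kappa}. \tag{4.6}$$

Let $s:=\bar\zeta/N_a$. Given $\mathcal Y$ and $X$, it has variance $1/N_a$ and is independent of the variables $\xi_j-sb_j$, $j\ge1$. Condition on these variables as well. Up to an irrelevant constant factor, the weights $we^\xi$ then depend on $s$ exactly as in Lem. 3.3. By (4.6), $\sigma^2=1/N_a$ is bounded above and below.

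Lem. 3.3 and (4.4) give a constant $c_0>0$ such that
$$(1-|a|^2)^2\,\partial_a\partial_{\bar a}F\ge c_0F\qquad\text{for }h\ge1 .$$
On the other hand,
$$(1-|a|^2)^2\,\partial_a\partial_{\bar a}h^{-\delta}=\delta(1+\delta|a|^2)\,h^{-\delta}.$$
Choose $\delta\in(0,1)$ with $\delta(1+\delta)\le c_0$. Then $F-C_0h^{-\delta}$ is strictly subharmonic wherever it is positive. By Step 2 it is non-positive on the boundary of the disc $\{h\ge1\}$. Hence $F\le C_0h^{-\delta}$ in that disc. Since $1-T\le T^{-1}-1$ and $h\le\beta$, we obtain
$$\mathbb ET_a\ge\mathbb P(\mathcal N)-F(a)\ge1-Ch^{-\delta}. \tag{4.7}$$

*Step 4: removal of the auxiliary field.* The variable
$$\kappa\,\mathbb E[X(b_a)\,|\,\mathcal Y]+(1-\kappa)(\zeta-na)$$
is $\mathcal G$-measurable. Its mean square distance from $X(b_a)$ is therefore at least $\mathbb ET_a$. By (4.5) and (4.6),
$$\mathbb ET_a\le\kappa^2V(a)+(1-\kappa)^2N_a\le\kappa^2V(a)+1-\kappa+4\pi/h .$$
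Together with (4.7), this gives $\kappa^2V(a)\ge\kappa-Ch^{-\delta}$. ∎

## 5 Two conditional gases

Fix $\lfloor\beta/2\rfloor$ equally spaced points of $\mathbb T$, called *nodes*. Their spacing lies between $2$ and $3$.

**Lemma 5.1 (charges).** *If $\alpha\ge1$, there is a system satisfying Hyp. 4.1 with $\kappa=1/\alpha$ and*
$$\kappa V(a)\le\sum_jp_j\big(1-\mu(k_j)\big)+C/h,\qquad h\ge1 .$$

*Proof.* To the gas $q$ of Subsect. 2.3, add an independent Poisson process of *ghost* points, with intensity $z/2$ for each sign. The points of $q$ are called *real*. Before the reweighting (2.3), all points together form a Poisson process whose marks, real or ghost, are independent and fair.

Attach to each node a *window*, an arc of length $\lambda:=\min\{1,1/6z\}$ starting at the node. Let $\Sigma$ consist of the points that are alone in a window. Let $\mathcal Y$ be generated by the positions and signs of all points and by the marks of the points outside $\Sigma$. Let $X\subset\Sigma$ consist of the real positive points and the negative ghosts. Then
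$$q=q_{\mathcal Y}+X,$$
where $q_{\mathcal Y}$ is $\mathcal Y$-measurable. Neutrality determines $|X|$, and (2.3) gives (a) with $v=v_{\rm c}$ and $w=\exp(-v_{\rm c}*q_{\mathcal Y})$.

To prove (b), consider $r$ windows, and let $N$ be the number of real points in them. By (2.4) with $u=3$,
$$\mathbb P(N\ge r/2)\le2^{-r}e^{3z\lambda r}\le2^{-r}e^{r/2}.$$
Outside this event, at least $r/2$ windows contain no real point. Each of them independently receives exactly one ghost, of a prescribed sign, with probability $\frac12z\lambda e^{-z\lambda}$. Both signs therefore occur, except with probability $Ce^{-cr}$. This proves (b).

With $U:=v_{\rm c}*q$, the ratio in (c) equals
$$\exp\big(U(t')-U(t)+v_{\rm c}(0)-v_{\rm c}(t'-t)\big).$$
The process $U$ is continuous and satisfies (2.2) by (2.4). So (c) follows from Lem. 2.4.

Finally, translation invariance and (2.5) give
$$V(a)\le\mathbb E|q(b_a)|^2=\sum_jp_j\frac{2\pi K(k_j)}{k_j}\big(1-\mu(k_j)\big).$$
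We conclude with $2\pi K(k)/k\le\alpha+Ck$ and (4.1). ∎

**Lemma 5.2 (kinks).** *If $\alpha\le1$, there is a system satisfying Hyp. 4.1 with $\kappa=\alpha$ and*
$$\kappa V(a)\le\sum_jp_j\,\mu(k_j)+C/h,\qquad h\ge1 .$$

*Proof.* Let $\vartheta:=\frac32\tau$, with $\tau$ as in Sect. 4. Then $\hat\vartheta(k)=1+O(k^2)$, and $\hat\vartheta$ is comparable to $(1+k^2)^{-1}$. Let $\gamma$ be the odd function on $\mathbb T$ with $\gamma'=2\pi(\vartheta-1/\beta)$. For $t\in[0,\beta)$, put
$$\gamma_t(u):=\gamma(u-t)-2\pi t/\beta .$$
Outside the arc $|u-t|<1$, this function equals $\pi-2\pi u/\beta$ modulo $2\pi$, independently of $t$. Moreover, $\langle\gamma_t,K\gamma_{t'}\rangle=v_{\rm k}(t-t')$, where the kernel $v_{\rm k}$ has the symbol
$$\hat v_{\rm k}(k)=4\pi^2\,\hat\vartheta(k)^2K(k)/k^2 .$$
This kernel has strength $2\pi\eta=\alpha$.

Let $\Sigma$ be the set of nodes. Let $X\subset\Sigma$ be a uniformly distributed subset, independent of the path $\varphi$ drawn from (1.2). Then (b) is immediate. Put
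$$\Gamma_X:=\sum_{t\in X}\gamma_t,\qquad\psi:=\varphi-\Gamma_X,\qquad\mathcal Y:=\sigma(\psi,|X|).$$
Paths are taken modulo the constant $2\pi$. The measure $\mathbb P_0$ is invariant under adding constants. By the Cameron–Martin formula, $\pi_{\mathcal Y}(X)$ is therefore proportional to
$$\exp\Big(-\frac12v_{\rm k}(X,X)-\langle\psi,K\Gamma_X\rangle+z\int\cos(\psi+\Gamma_X)\Big).$$
The arcs $|u-t|<1$, $t\in\Sigma$, are disjoint. For fixed $|X|$, the last integral is thus a constant plus a sum over $t\in X$ of $\mathcal Y$-measurable terms, each bounded by $4$. This proves (a).

With $U(t):=\langle\varphi,K\gamma_t\rangle$, the ratio in (c) is at most
$$\exp\big(U(t')-U(t)+v_{\rm k}(0)-v_{\rm k}(t'-t)+8z\big).$$
So (c) follows from (2.4) and Lem. 2.4.

Consider finally the linear functional
$$L(\varphi):=\sum_{j\ge1}b_j\,\frac{-ik_j\,\hat\varphi(-k_j)}{2\pi\hat\vartheta(k_j)} .$$
It satisfies $L(\gamma_t)=b_a(x(t))+a$. Hence $L(\varphi)-X(b_a)$ is $\mathcal Y$-measurable, and
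$$\alpha V(a)\le\alpha\langle|L(\varphi)|^2\rangle=\sum_jp_j\frac{\eta k_j}{\hat\vartheta(k_j)^2K(k_j)}\,\mu(k_j).$$
The fraction is at most $1+C(k_j+k_j^4)$, and we conclude with (4.1). ∎

## 6 Proofs of the main theorems

*Proof of Thm. 1.1.* Let $k=k_l\le1$, and choose $a$ with $1-|a|^2=1/l$. Then $h=2\pi/k\ge1$.

Suppose that $\alpha\ne1$. Put $\nu:=\mu$ if $\alpha>1$, and $\nu:=1-\mu$ if $\alpha<1$. Thm. 4.2, combined with Lem. 5.1 or Lem. 5.2, gives
$$\sum_jp_j\,\nu(k_j)\le Ch^{-\delta}\le Ck^\delta .$$
For $l\le j<2l$ we have $p_j\ge c/l$, and $\nu(k_j)\ge c\,\nu(k)$ by Lem. 2.6. Hence $\nu(k)\le Ck^\delta$.

Since $0\le\nu\le1$ and $K(k)\ge c|k|(1+|k|)$, it follows that $\beta^{-1}\sum_k\nu(k)/K(k)\le C$. Inserting this into (1.3) proves the statements on $M_\beta$ in (1) and (2).

If $\alpha=1$, both lemmas apply, and $\beta\ge2\pi/k$ is large when $k$ is small. For $\nu=\mu$ and for $\nu=1-\mu$, Thm. 4.2 then gives
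$$\sum_jp_j\,\nu(k_j)\ge c-Ck .$$
By Lem. 2.6 and (4.1), the left hand side is at most $C\nu(k)$. This proves (3). ∎

*Proof of Thm. 1.2.* Given a positive, even, $2\pi$-periodic symbol $\hat v$, consider the integer-valued configurations $q$ on $\mathbb Z/\beta\mathbb Z$ with total charge zero and weight $e^{-v(q,q)/2}$. Here $v$ is the kernel whose symbol is $\hat v$ restricted to $[-\pi,\pi]$, with half weight at the end points. Put
$$\nu(k):=1-\hat v(k)\,\beta^{-1}\mathbb E|\hat q(k)|^2 .$$
Poisson summation shows that $\mathbb E\,e^{v(q,d)}\le e^{v(d,d)/2}$ for real $d$ on the lattice with total mass zero. Thus $0\le\nu\le1$.

Two such gases are associated with the chain.

- The increments $(\varphi_{t+1}-\varphi_t)/2\pi$ form one, with $\hat v=4\pi^2K/|1-e^{ik}|^2$, $\kappa=\alpha$ and $\nu=1-\mu$.
- By Poisson summation, the gas with $\hat v=1/K$ has $\kappa=1/\alpha$ and $\nu=\mu$.

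Take the one with $\kappa<1$. Let $\Sigma:=\mathbb Z/\beta\mathbb Z$, let $X$ be an independent uniformly distributed subset, and put $\mathcal Y:=\sigma(q-X)$. Then (a) and (b) of Hyp. 4.1 are immediate, and (c) follows from Lem. 2.4 as in Lem. 5.1.

For $a\in[0,1)$, periodicity and neutrality give
$$q(b_a)=(1-a^\beta)^{-1}\sum_{j=1}^{\beta-1}b_j\,\hat q(-k_j),\qquad a^\beta\le e^{-h/2}.$$
For $j\le\beta/2$ we have $2\pi\kappa/(k_j\hat v(k_j))\le1+Ck_j$. For $\beta/2<j<\beta$ this ratio is bounded, and $\sum_{j>\beta/2}p_j\le C/h$. Therefore
$$\kappa V(a)\le\kappa\,\mathbb E|q(b_a)|^2\le1-\sum_{j\le\beta/2}p_j\,\nu(k_j)+C/h .$$
Apply Thm. 4.2 with $1-a^2=1/l$, for $l=1,2,4,\dots\le\beta/2$. This gives
$$\sum_{l\le j<2l,\ j\le\beta/2}\frac{\nu(k_j)}j\le C\Big(\frac l\beta\Big)^\delta .$$
Summing over $l$ shows that $\sum_{j\le\beta/2}\nu(k_j)/j\le C$. Both assertions now follow from (1.3). ∎
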